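# A SATURATED IDEAL OVER THE FIRST INACCESSIBLE

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the first inaccessible cardinal $\kappa$ can carry a normal $\kappa^+$-saturated ideal. The ideal can be taken to be the nonstationary ideal restricted to a stationary set. In particular, it is consistent that the cofinality of the first inaccessible can be changed without collapsing cardinals.

## 0. Introduction

Gitik's paper [Gi] ends with questions on saturatedness of $NS_\kappa$ and on precipitous ideals over the first inaccessible. By Gitik and Shelah [Gi-Sh], $NS_\kappa$ is never saturated over an inaccessible, even when restricted to a fixed cofinality. Its restriction to a suitable stationary set can be saturated, by Jech and Woodin [Je-Wo] and Gitik [Gi1], but in their models $\kappa$ is a limit of inaccessibles. For the first inaccessible, [Gi] records only precipitousness. We know of no earlier model with a saturated ideal there.

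**Main Theorem.** *Assume GCH. Suppose that some normal measure over $\kappa$ concentrates on cardinals $\delta$ which are $\delta^+$-supercompact. Then in a generic extension:*

1. *$\kappa$ is inaccessible and there are no weakly inaccessible cardinals below it;*
2. *$NS_\kappa\restriction S$ is $\kappa^+$-saturated for some stationary set $S$ of ordinals of cofinality $\omega$.*

A $\kappa^{++}$-supercompact $\kappa$ satisfies the assumption. The degree of saturation is optimal, since a $\kappa$-complete $\kappa$-saturated ideal makes $\kappa$ weakly Mahlo [So]. By [Gi-Sh], $S$ cannot consist of all ordinals of cofinality $\omega$.

The difficulty is as follows. The inaccessibles below $\kappa$ are destroyed by a product of collapses with supports bounded in $\kappa$. In a generic ultrapower $\kappa$ is singular, and there the same product has full support. So one filter has to be generic for both products. Moreover, the passage from the first extension to the second has to satisfy the $\kappa^+$-c.c.

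Section 1 defines the collapse. Section 2 gives a Prikry forcing after which a generic for the full product is generic for the bounded one. Section 3 obtains the chain condition. A saturated ideal is constructed in Section 4, and in Section 5 it is turned into $NS_\kappa\restriction S$.

Several known ideas are used.

- Absorbing distributive forcings into a Prikry forcing is due to Gitik; see [Be-Gi-Ha]. Our way of adding $\kappa^+$ Cohen sets follows Benhamou and Gitik [Be-Gi].
- Section 3 adapts Magidor's interleaved collapses and Woodin's guiding generics; see [Gi2].
- The iteration in Section 4, and the definition of an ultrafilter by a sequence of direct extensions, come from [Gi1].
- Section 5 adapts a method of Woodin and Foreman–Komjáth [Fo-Ko]. Eskew [Es] has a general version for successor cardinals.

A related result without the axiom of choice is that the first inaccessible can be measurable [Gi-Ha-Ka].

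We write $q\le p$ when $q$ is stronger. An order is $\lambda$-closed if descending sequences of length less than $\lambda$ have lower bounds. Saturated means $\kappa^+$-saturated. For basic facts on generic ultrapowers we refer to [Fo].

## 1. On making $\kappa$ the first inaccessible

In Sections 1–3, $V$ is any model of ZFC in which $\kappa$ is an inaccessible limit of inaccessibles. For a cardinal $\xi$ let $\xi^*=(2^\xi)^+$.

**Definition 1.1.** A *plan* is a nonempty closed bounded set $c\subseteq\kappa$ whose limit points are singular cardinals and whose other points are $\omega$ or inaccessible. Let $\mathbb A(c)$ be the full support product
$$\prod_{\xi\in c\cap\max c}\mathrm{Col}(\xi^*,<\xi'),$$
where $\xi'$ is the next point of $c$ after $\xi$.

Let $\mathbb P^\nu$ consist of the pairs $(c,a)$ such that $a\in\mathbb A(c)$ and $c$ is a final segment of a plan, with $\min c=\nu$. Here $\mathbb A(c)$ is given by the same formula. Set $(c',a')\le(c,a)$ if $c'$ end-extends $c$ and $a'\restriction\max c\le a$. Let $\mathbb P=\mathbb P^\omega$.

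A condition $(c,a)\in\mathbb P$ and a condition $b\in\mathbb P^{\max c}$ have an obvious concatenation $(c,a)^\frown b$. Thus
$$\mathbb P/(c,a)\ \cong\ \mathbb A(c)/a\ \times\ \mathbb P^{\max c}.$$
A generic $h\subseteq\mathbb P$ gives a club $C$, the union of its plans. For each plan $c$ which is an initial segment of $C$, it also gives a generic $h\restriction c\subseteq\mathbb A(c)$.

**Lemma 1.2.**

(a) *$|\mathbb A(c)|\le 2^{\max c}$, and $\mathbb P^\nu$ is $\nu^*$-closed.*

(b) *Every sequence of ordinals of length less than $\kappa$ in $V[h]$ belongs to some $V[h\restriction c]$. Hence $\kappa$ remains inaccessible.*

(c) *If every weakly inaccessible below $\kappa$ is inaccessible in $V$, then $\kappa$ is the first weakly inaccessible of $V[h]$.*

**Proof:** (a) The bound on the size is clear. Consider a descending sequence in $\mathbb P^\nu$ of length at most $2^\nu$, and take unions coordinatewise. If the maxima of the plans do not stabilize, their supremum $\gamma$ is a limit of inaccessibles above $\nu$. Then $\mathrm{cf}\,\gamma\le2^\nu<\gamma$, so $\gamma$ may be added as a top point.

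(b) This follows from (a), the factorization and Easton's lemma.

(c) Suppose that $\rho<\kappa$ is weakly inaccessible in $V[h]$. Then it is inaccessible in $V$, so it is not a limit point of $C$. Hence $\xi^*<\rho\le\xi'$ for some consecutive points $\xi<\xi'$ of $C$. But no cardinals remain between $\xi^*$ and $\xi'$. Contradiction. $\square$

## 2. On a Prikry forcing which absorbs the collapse

Let $\mathbb C$ be the forcing of partial functions from $\kappa^+\times\kappa$ to $V_\kappa$ of size less than $\kappa$. It is included for the sake of Section 5.

Since $\kappa^{<\kappa}=\kappa$, the Engelking–Karłowicz theorem [En-Ka] gives functions
$$f_\eta:\kappa^+\to2,\qquad g_\eta:\kappa^+\times\kappa\to V_\kappa\qquad(\eta<\kappa)$$
such that every pair of partial functions of these kinds, of size less than $\kappa$, is extended by some $(f_\eta,g_\eta)$. Call such a sequence a *dense list*, and fix one.

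A *point* is a triple $x=(c_x,a_x,\eta_x)$, where $\eta_x<\kappa$ and $(c_x,a_x)\in\mathbb P^\nu$ for an inaccessible $\nu=\nu(x)$. Let $\mathrm{top}(x)=\max c_x$. We say that $x$ *keeps* $\alpha$ if $f_{\eta_x}(\alpha)=1$.

A *stem* is a finite sequence $s=\langle x_0,\dots,x_{n-1}\rangle$ of points with $x_i\in V_{\nu(x_{i+1})}$. Let $\mathrm{top}(s)$ be the top of its last point, and let $\mathrm{top}(\emptyset)=0$. Define $K_s:\kappa^+\times\mathrm{top}(s)\to V_\kappa$ by recursion:
$$K_{s^\frown x}(\alpha,\iota)=\begin{cases}K_s(\alpha,\iota)&\text{if $x$ keeps $\alpha$ and }\iota<\mathrm{top}(s),\\ g_{\eta_x}(\alpha,\iota)&\text{otherwise.}\end{cases}$$

**Definition 2.1.** Let $E\subseteq\mathbb P\times\mathbb C$ be dense open. A point $x$ *reduces* $E$ if there is $u\subseteq\kappa^+$ of size less than $\kappa$ with the following property. For every stem $s^\frown x$ and every plan $c$ with minimum $\omega$ and maximum $\nu(x)$, densely many $a\in\mathbb A(c)$ satisfy
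$$\big((c,a)^\frown(c_x,a_x),\ K_{s^\frown x}\restriction(u\times\mathrm{top}(x))\big)\in E.$$

**Lemma 2.2.** *Let $\nu<\kappa$ be inaccessible. Let $\mathcal E$ be a family of at most $2^\nu$ dense open subsets of $\mathbb P\times\mathbb C$, and let $u_0\subseteq\kappa^+$ have size at most $2^\nu$. Then some point $x$ with $\nu(x)=\nu$ keeps all members of $u_0$ and reduces all members of $\mathcal E$.*

**Proof:** For $k\in\mathbb C$ and a stem $s$, let $k[s]$ be the condition which equals $K_s$ on $u_0\times\mathrm{top}(s)$ and equals $k$ outside this set.

Enumerate the quadruples $(E,s,c,a)$, where $E\in\mathcal E$, $s\in V_\nu$ is a stem, $c$ is a plan from $\omega$ to $\nu$, and $a\in\mathbb A(c)$. There are at most $2^\nu$ of them. Along this enumeration we build a descending sequence in $\mathbb P^\nu\times\mathbb C$, using Lemma 1.2(a) at limits.

Let $(b,k)$ be the current condition and $(E,s,c,a)$ the current quadruple. Pick
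$$\big((c,a')^\frown b',\,l\big)\in E\quad\text{below}\quad\big((c,a)^\frown b,\,k[s]\big).$$
Let $k'$ be the union of $k$ with the part of $l$ outside $u_0\times\mathrm{top}(s)$. Then $k'$ is a function and $k'[s]=l$. Continue with $(b',k')$.

Let $(b,k)$ be a lower bound of the whole sequence. Extend $b$ so that its maximum exceeds every second coordinate in $\mathrm{dom}\,k$. Let $u$ consist of $u_0$ and all first coordinates in $\mathrm{dom}\,k$. Choose $\eta$ so that $g_\eta\supseteq k$, and $f_\eta$ is $1$ on $u_0$ and $0$ on $u\setminus u_0$.

Let $x$ be the point given by $b$ and $\eta$. For every stem $s\in V_\nu$ we have $K_{s^\frown x}\restriction(u\times\mathrm{top}(x))\supseteq k[s]$. The sets in $\mathcal E$ are open, so $x$ is as required. $\square$

**Definition 2.3.** Let $\mathcal D$ be a $\kappa$-complete ultrafilter over the set of points. "Most $x$" will mean all $x$ in some member of $\mathcal D$. We call $\mathcal D$ *good* if:

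(i) for each $\gamma<\kappa$ most $x$ have $\nu(x)>\gamma$, and every function $\varphi$ with $\varphi(x)\in V_{\nu(x)}$ is constant on a member of $\mathcal D$;

(ii) each $\alpha<\kappa^+$ is kept by most $x$;

(iii) each dense open $E\subseteq\mathbb P\times\mathbb C$ is reduced by most $x$.

Let $\mathcal D$ be good, and let $\mathrm{Pr}(\mathcal D)$ be its tree Prikry forcing. A condition is a pair $(s,T)$, where $T$ is a tree of stems with trunk $s$, and each $t\in T$ extending $s$ has $t^\frown x\in T$ for most $x$. Extensions are subtrees. An extension is *direct*, written $\le^*$, if the trunk is unchanged.

This forcing has the $\kappa^+$-c.c., $\le^*$ is $\kappa$-closed, and every statement is decided by a direct extension (the Prikry property). See [Gi2, Section 1]. In particular it adds no bounded subsets of $\kappa$.

Let $\vec x=\langle x_n\mid n<\omega\rangle$ be a generic sequence. Set
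$$C=\{\omega\}\cup\bigcup_n c_{x_n}.$$
This is a club in $\kappa$ whose closed bounded initial segments are plans in $V$. Let $\mathbb A=\mathbb A(C\cup\{\kappa\})$ be the full support product, computed in $V[\vec x]$. Let $a^*\in\mathbb A$ be the union of the $a_{x_n}$, with trivial values at the remaining coordinates.

By (ii) and genericity, each $\alpha$ is kept by all but finitely many $x_n$. So $K_{\vec x\restriction n}(\alpha,\iota)$ has an eventual value $K(\alpha,\iota)$. We identify the function $K$ with the filter of its restrictions which lie in $\mathbb C$.

**Proposition 2.4.** *In an extension of $V[\vec x]$, let $H\subseteq\mathbb A$ be a filter containing $a^*$. Suppose that for each plan $c$ which is an initial segment of $C$, the projection $H\restriction c$ is $V$-generic for $\mathbb A(c)$. Let $h$ be the set of all $(c,a)$ with such $c$ and with $a\in H\restriction c$. Then $h\times K$ is $V$-generic for $\mathbb P\times\mathbb C$.*

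**Proof:** Clearly $h\times K$ is a filter. Let $E\in V$ be dense open. Given $(s,T)$, use (iii) to pick $x$ with $s^\frown x\in T$ which reduces $E$, with a witness $u$. By (ii) and $\kappa$-completeness, the tree above $s^\frown x$ can be shrunk so that all later points keep all of $u$.

So by genericity some $x_n$ reduces $E$ with a witness $u$ kept by every later $x_m$. Then $K$ agrees with $K_{\vec x\restriction(n+1)}$ on $u\times\mathrm{top}(x_n)$. Let $c=C\cap(\nu(x_n)+1)$. Some $a\in H\restriction c$ belongs to the dense set of Definition 2.1. Since $a^*\in H$, the resulting member of $E$ lies in $h\times K$. $\square$

## 3. On the chain condition

The product $\mathbb A$ does not have the $\kappa^+$-c.c. However, we need a generic for it only over an ultrapower.

**Proposition 3.1.** *Let $M$ be an inner model of ZFC which is closed under $\kappa$-sequences and contains the dense list and a good $\mathcal D$. Suppose that only $\kappa^+$ subsets of $H(\kappa^+)$ belong to $M$. Then some $\kappa^+$-c.c. forcing $\mathbb B$ adds a sequence $\vec x$ and a filter $H$ such that $\vec x$ is $V$-generic for $\mathrm{Pr}(\mathcal D)$, and $H$ is $M[\vec x]$-generic for $\mathbb A$ with $a^*\in H$.*

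**Proof:** By the chain condition, all maximal antichains of $\mathrm{Pr}(\mathcal D)$ are in $M$. So an $M$-generic $\vec x$ is $V$-generic. Also $M[\vec x]$ is closed under $\kappa$-sequences in $V[\vec x]$, so both models compute the same $\mathbb A$.

For a point $x$ let
$$\mathbb A^+(x)=\mathbb A(c_x)/a_x\ \times\ \mathrm{Col}(\mathrm{top}(x)^*,<\kappa).$$
We regard its elements as functions on $c_x$. For a stem $s$, let $c_s$ be the union of $\{\omega\}$ and the plans of the points of $s$. Let $\mathbb A^+(s)$ consist of those elements of $\mathbb A(c_s)\times\mathrm{Col}((\max c_s)^*,<\kappa)$ which extend $a_x$ for each $x$ in $s$.

A *guide* is a function $F$ on the nonempty stems with $F(s^\frown x)\in\mathbb A^+(x)$. Set $F'\le F$ if for every $s$, for most $x$, $F'(s^\frown x)\le F(s^\frown x)$. Let $\mathbb T$ be this preorder. It belongs to $M$ and is a subset of $H(\kappa^+)$.

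**Claim 1.** *$\mathbb T$ is $\kappa^+$-closed.*

**Proof:** Let $\langle F_\xi\mid\xi<\rho\rangle$ be descending, with $\rho\le\kappa$. Fix $s$. For most $x$ the sequence
$$\langle F_\xi(s^\frown x)\mid\xi<\min(\rho,\nu(x))\rangle$$
is descending. Otherwise, by (i), one pair of indices would be a counterexample for most $x$.

For such $x$ let $F(s^\frown x)$ be a lower bound, which exists since $\mathbb A^+(x)$ is $\nu(x)^*$-closed. Define $F$ arbitrarily elsewhere. Then $F\le F_\xi$ for every $\xi$. $\square$

Given $a\in\mathbb A^+(s)$, a guide $F$ and a stem $t$ extending $s$, put
$$a_t=a\cup\bigcup\{F(t\restriction n)\mid |s|<n\le|t|\}\in\mathbb A^+(t).$$
Let $\mathbb Q$ consist of the quadruples $(s,T,a,F)$, with $a,F$ as above, such that $(s,T)\in\mathrm{Pr}(\mathcal D)$ and $a_t\in V_{\nu(y)}$ whenever $s\subseteq t$ and $t^\frown y\in T$.

Such a quadruple represents the condition of $\mathrm{Pr}(\mathcal D)*(\mathbb A/a^*)$ whose second coordinate names $\bigcup_n a_{\vec x\restriction n}$. We order $\mathbb Q$ accordingly. Thus $(s',T',a',F')\le(s,T,a,F)$ iff $(s',T')\le(s,T)$ and $a'_t\le a_t$ for all $t\in T'$ extending $s'$.

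**Claim 2.** *In $M$, $\mathbb Q$ is dense in $\mathrm{Pr}(\mathcal D)*(\mathbb A/a^*)$.*

**Proof:** Let $((s,T),\dot a)$ be a condition, and let $t\in T$ extend $s$. If $t^\frown y\in T$, the part of $T$ through $t^\frown y$ forces that $\dot a\restriction c_t$ lies in $\mathbb A^+(t)\cap V_{\nu(y)}$. This set has size less than $\kappa$, so a direct extension decides $\dot a\restriction c_t$. By (i), the value is the same for most $y$. Call it $v(t)$. So there is a condition $(t,T^t)\le(s,T)$ forcing $\dot a\restriction c_t=v(t)$.

Let $T'$ consist of the $t\in T$ which belong to $T^{t'}$ whenever $s\subseteq t'\subseteq t$. Only finitely many large sets are intersected at each node, so $(s,T')$ is a condition. Put $a=v(s)$. Put $F(t^\frown y)=v(t^\frown y)\restriction c_y$ for $t^\frown y\in T'$ above $s$, and define $F$ arbitrarily elsewhere. Then $(s,T',a,F)$ extends the given condition. $\square$

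Two observations will be used.

(A) If $(s,T,a,F)\in\mathbb Q$ and $F'\le F$, then shrinking the tree gives $T'$ with $(s,T',a,F')\le(s,T,a,F)$.

(B) If $(s',T',a',F')\le(s,T,a,F)$, we may assume that $F'\le F$. Indeed, the inequality holds pointwise on the part of $T'$ above $s'$. Elsewhere $F'$ can be replaced by $F$ without changing the condition represented.

By Claim 1 and the assumption on $M$, there is in $V$ a filter $\Gamma\subseteq\mathbb T$ meeting all dense sets of $M$. Let
$$\mathbb B=\{(s,T,a,F)\in\mathbb Q\mid F\in\Gamma\}.$$
By (A), two members of $\mathbb B$ with the same $(s,a)$ are compatible in $\mathbb B$. There are $\kappa$ such pairs, so $\mathbb B$ has the $\kappa^+$-c.c.

**Claim 3.** *If $D\in M$ is dense open in $\mathbb Q$, then $D\cap\mathbb B$ is dense in $\mathbb B$.*

**Proof:** Say that $F$ *serves* $(s,a)$ if $(s,T,a,F)\in D$ for some $T$. By (A), this passes to stronger guides. Let $D^*$ be the set of $F$ which serve every pair served by some $F'\le F$. Then $D^*\in M$. Treating the $\kappa$ pairs in turn and using Claim 1 shows that $D^*$ is dense.

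Let $q=(s,T,a,F)\in\mathbb B$. Pick $F_1\le F$ in $\Gamma\cap D^*$, and use (A) to get $q_1=(s,T_1,a,F_1)\le q$. Extend $q_1$ to $(s',T',a',F')\in D$. By (B) we may take $F'\le F_1$.

So $F_1$ serves $(s',a')$, say with the tree $T''$. Then $(s',T'\cap T'',a',F_1)$ belongs to $D\cap\mathbb B$ and extends $q_1$. $\square$

By Claims 2 and 3, a $V$-generic subset of $\mathbb B$ generates an $M$-generic filter on $\mathrm{Pr}(\mathcal D)*(\mathbb A/a^*)$. $\square$

## 4. On a saturated ideal over the first inaccessible

**Theorem 4.1.** *Under the assumptions of the Main Theorem, there is a generic extension $W$ in which:*

1. *$\kappa$ is inaccessible, it is the first weakly inaccessible, and $2^\kappa=\kappa^+$;*
2. *there is a normal saturated ideal $I$ over $\kappa$ concentrating on cofinality $\omega$;*
3. *forcing with $\mathcal P(\kappa)/I$ adds a $W$-generic for $\mathrm{Add}(\kappa,\kappa^+)^W$.*

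**Proof:** Let $A=\{\delta<\kappa\mid\delta\text{ is }\delta^+\text{-supercompact}\}$. We define an Easton support iteration $\langle\mathcal P_\gamma\mid\gamma\le\kappa\rangle$ of Prikry type forcings, in the sense of [Gi1] and [Gi2, Section 6]. At $\delta\in A$ we choose a dense list and a good ultrafilter $\mathcal D_\delta$ for $\delta$, and force with $\mathrm{Pr}(\mathcal D_\delta)$. The other stages are trivial. Claim 1 below shows, by induction on $\delta$, that this is possible.

We use two standard properties of such iterations.

- If $\delta$ is Mahlo, then $\mathcal P_\delta\subseteq V_\delta$ and it has the $\delta$-c.c.
- The part of the iteration after stage $\gamma$ has the Prikry property. Its direct extension order is $\delta$-closed, where $\delta$ is the next nontrivial stage.

So all subsets of $\gamma$ are added by $\mathcal P_{\gamma+1}$, whose size is below the next inaccessible. It follows that for $\delta\in A\cup\{\kappa\}$, $\mathcal P_\delta$ forces that $\delta$ is an inaccessible limit of inaccessibles and $2^\delta=\delta^+$. It also forces that every weakly inaccessible below $\delta$ is inaccessible.

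**Claim 1.** *Let $\delta\in A$ and let $G_\delta\subseteq\mathcal P_\delta$ be generic. In $V[G_\delta]$, every dense list for $\delta$ has a good ultrafilter.*

**Proof:** Let $i:V\to M'$ be an ultrapower by a normal measure over $\mathcal P_\delta(\delta^+)$, with $i(\delta)$ least possible. Then $\delta$ is not $\delta^+$-supercompact in $M'$. So $i(\mathcal P_\delta)=\mathcal P_\delta*\dot{\mathbb R}$, where in $M'[G_\delta]$ the forcing $\mathbb R$ has the Prikry property and a $\delta^{++}$-closed direct extension order.

In $V[G_\delta]$, the forcing $\mathbb P\times\mathbb C$ for $\delta$ has size $\delta^+$ and the $\delta^+$-c.c. So there are names $\dot E_\xi$ $(\xi<\delta^+)$ for dense open sets such that every dense open set contains one of them. There are also names $\dot Y_\xi$ $(\xi<\delta^+)$ for all sets of points. The sequences $\langle i(\dot E_\xi)\rangle$ and $\langle i(\dot Y_\xi)\rangle$, and the set $i''\delta^+$, belong to $M'$.

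After forcing with $\mathbb R$ over $M'[G_\delta]$, $\delta$ is still inaccessible. Apply Lemma 2.2 there to the cardinal $i(\delta)$ and the image of the dense list, with $\nu=\delta$. We get a name $\dot x$ for a point with $\nu(\dot x)=\delta$ which keeps $i''\delta^+$ and reduces each $i(\dot E_\xi)$. By closure and the Prikry property, a single $t\in\mathbb R$ decides all the statements $\dot x\in i(\dot Y_\xi)$.

If $g\ni t$ is generic, then $i$ extends to $\hat\imath:V[G_\delta]\to M'[G_\delta][g]$. The ultrafilter $\{Y\mid\dot x^g\in\hat\imath(Y)\}$ is determined by $t$, so it lies in $V[G_\delta]$. It is $\delta$-complete. It satisfies (ii) and (iii) by the choice of $\dot x$. It satisfies (i) since $\nu(\dot x)=\delta$, and the two models have the same $V_\delta$, which $\hat\imath$ fixes pointwise. $\square$

Let $j:V\to M$ be the ultrapower by a normal measure containing $A$. Let $G\subseteq\mathcal P_\kappa$ be generic. Since $\kappa\in j(A)$,
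$$j(\mathcal P_\kappa)=\mathcal P_\kappa*\mathrm{Pr}(\mathcal D)*\mathbb R,$$
where $\mathcal D$ is good in $M[G]$.

The model $M[G]$ is closed under $\kappa$-sequences in $V[G]$. So it contains all sets of points and all maximal antichains of $\mathbb P\times\mathbb C$. Hence $\mathcal D$ is good in $V[G]$. Also $j(\kappa)$ is inaccessible in $M[G]$ and has cardinality $\kappa^+$ in $V[G]$. So Proposition 3.1 applies to $M[G]\subseteq V[G]$.

Let $V^*$ be a $\mathbb B$-generic extension of $V[G]$, and let $\vec x,C,H,h,K$ be the objects it provides. By Proposition 2.4, $h\times K$ is $V[G]$-generic for $\mathbb P\times\mathbb C$. Set
$$W=V[G][h].$$
The forcing $\mathcal P_\kappa*\mathbb P$ has a dense subset contained in $V_\kappa$. Together with Lemma 1.2 this gives (1).

The model $W$ lies between $V[G]$ and its $\kappa^+$-c.c. extension $V^*$. Therefore $V^*$ is a $\kappa^+$-c.c. generic extension of $W$.

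Call a uniform ultrafilter on $\mathcal P(\kappa)^W$ *$W$-normal* if it is closed under diagonal intersections of sequences from $W$.

**Claim 2.** *In $V^*$ there is a $W$-normal ultrafilter $U$ such that $A\in U$ and $\vec x\in W[U]$.*

**Proof:** Let $M_1=M[G][\vec x]$, and compute $\kappa^*$ in $M_1$. The forcing $\mathbb R$ adds no subsets of $\kappa^*$ to $M_1$. In the extension by $\mathbb R$, $\kappa$ is singular. So $C\cup\{\kappa\}$ is a plan for $j(\kappa)$ there, and
$$j(\mathbb P)/(C\cup\{\kappa\},a^*)\ \cong\ \mathbb A/a^*\ \times\ j(\mathbb P)^\kappa.$$

In $M_1$ let $\mathbb S=\mathbb R*j(\mathbb P)^\kappa$. Call an extension in $\mathbb S$ direct if it is direct in the first coordinate. Then $\mathbb S$ has the Prikry property, and by Lemma 1.2(a) its direct extension order is $\kappa^*$-closed. Since $|\mathbb A|<\kappa^*$, every $\mathbb S$-name for a subset of $\mathbb A$ is decided by a direct extension of any given condition.

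Suppose that $g\subseteq\mathbb S$ is generic over $V^*$. Then $g$ and $H$ are mutually generic over $M_1$. With $G$ and $\vec x$ they give an $M$-generic for $j(\mathcal P_\kappa*\mathbb P)$, whose $j(\mathbb P)$-part contains $h$. Since $j$ fixes $V_\kappa$ pointwise, it extends to
$$j_g:W\to M_1[g][H].$$

In $V$ enumerate names $\langle\dot X_\xi\mid\xi<\kappa^+\rangle$ for all subsets of $\kappa$ in $W$, and let $X_\xi$ be their values. Let $\dot D_\xi\in M_1$ be an $\mathbb S$-name for
$$\{a\le a^*\mid a\Vdash_{\mathbb A}\kappa\in j(\dot X_\xi)\}.$$
In $V[G][\vec x]$ build a $\le^*$-descending sequence $\langle t_\xi\mid\xi<\kappa^+\rangle$ such that $t_{\xi+1}$ forces $\dot D_\xi=D_\xi$ for some $D_\xi\in M_1$. Limit stages are possible since $M_1$ is closed under $\kappa$-sequences in $V[G][\vec x]$. Set
$$U=\{X_\xi\mid H\cap D_\xi\ne\emptyset\}.$$

If $t_\zeta\in g$ and $\xi<\zeta$, then $H\cap D_\xi\neq\emptyset$ iff $\kappa\in j_g(X_\xi)$. So membership in $U$ does not depend on the index of a set. Moreover, on any $\kappa$ sets, $U$ agrees with the ultrafilter derived from some $j_g$. Hence $U$ is $W$-normal and $A\in U$.

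For $\delta\in A$ let $\langle x^\delta_n\mid n<\omega\rangle$ be the sequence which $G$ adds at $\delta$. Points are fixed by $j_g$. So $x_n$ is the unique point $x$ with $\{\delta\in A\mid x_n^\delta=x\}\in U$. Thus $\vec x\in W[U]$. $\square$

Let $\dot U$ be a name for $U$ in the $\kappa^+$-c.c. forcing leading from $W$ to $V^*$. Work below a condition of the generic which forces that $\dot U$ is $W$-normal. Set
$$I_0=\{X\in\mathcal P(\kappa)^W\mid\ \Vdash X\notin\dot U\}.$$
This is a normal ideal in $W$. It is saturated, since $X\mapsto\|X\in\dot U\|$ takes antichains to antichains. A maximal antichain of $\mathcal P(\kappa)/I_0$ therefore has size at most $\kappa$, and its diagonal union is in the dual filter. So $U$ is $W$-generic for $\mathcal P(\kappa)/I_0$.

**Claim 3.** *$W[U]$ contains a $W$-generic for $\mathrm{Add}(\kappa,\kappa^+)^W$.*

**Proof:** By Claim 2, $K\in W[U]$. We know that $K$ is $W$-generic for $\mathbb C=\mathbb C^{V[G]}$. View $\mathrm{Add}(\kappa,\kappa^+)$ as the forcing of partial functions from $\kappa^+\times\kappa$ to $\kappa$ of size less than $\kappa$.

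Suppose that $v=(c,\tau)$, where the plan $c$ is an initial segment of $C$ and $\tau$ is an $\mathbb A(c)$-name for an ordinal below $\kappa$. Then let $e(v)=\tau^{h\restriction c}$. For other $v$ let $e(v)=0$. The function $e$ is in $W$.

Let $k\in\mathbb C$, and let $l\in\mathrm{Add}(\kappa,\kappa^+)^W$ extend $e\circ k$. By Lemma 1.2(b), $l$ belongs to some $V[G][h\restriction c]$. So in $V[G]$ there are a set $d\supseteq\mathrm{dom}\,l$ of size less than $\kappa$ and $\mathbb A(c)$-names $\langle\tau_p\mid p\in d\rangle$, each in $V_\kappa$, such that $e(c,\tau_p)=l(p)$ for $p\in\mathrm{dom}\,l$.

Extend $k$ to $k'$ by putting $k'(p)=(c,\tau_p)$ for $p\in d\setminus\mathrm{dom}\,k$. Then $e\circ k'\supseteq l$. It follows by density that $e\circ K$ is generic over $W$. $\square$

Pick $Z\subseteq A$ in $U$ which forces the conclusion of Claim 3. All members of $A$ have cofinality $\omega$ in $W$. So $I=I_0\restriction Z$ is as required. $\square$

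## 5. On saturatedness of $NS_\kappa\restriction S$

We again write $V$ for the ground model. The following theorem will be applied in $W$.

**Theorem 5.1.** *Let $\kappa$ be inaccessible and $2^\kappa=\kappa^+$. Let $I$ be a normal saturated ideal over $\kappa$ such that forcing with $\mathcal P(\kappa)/I$ adds a $V$-generic for $\mathrm{Add}(\kappa,\kappa^+)$. Then in a generic extension with no new sequences of ordinals of length less than $\kappa$, there is a stationary $S$ such that $NS_\kappa\restriction S$ is saturated and contains $I$.*

**Proof:** We use an iteration $\langle R_\alpha\mid1\le\alpha\le\kappa^+\rangle$ with supports of size less than $\kappa$. Stage $0$ adds the characteristic function of a set $S\subseteq\kappa$ by initial segments. Stage $\beta>0$ adds, by closed bounded initial segments, a club $C_\beta$ disjoint from a set $T_\beta\subseteq S$. The names $\dot T_\beta$ will be chosen later. Claims 1 and 2 hold for any choice.

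Call $r$ *flat of height $\gamma$* if $r(0)$ has domain $\gamma+1$, $r(0)(\gamma)=0$, and each other coordinate in the support is the canonical name of a closed set with maximum $\gamma$.

**Claim 1.** *The flat conditions are dense in $R_\alpha$ and form a $\kappa$-closed order. $R_\alpha$ has the $\kappa^+$-c.c.*

**Proof:** For closure, take unions coordinatewise. If the supremum $\gamma$ of the heights is not attained, declare $\gamma\notin S$ and add $\gamma$ to each closed set. The height of a flat condition can be raised in the same way.

Density is proved by induction on $\alpha$. Let $r\in R_\alpha$. If $\alpha=\beta+1$, extend $r\restriction\beta$ to a flat condition which decides $r(\beta)$ and whose height $\gamma$ is above that set. Then add $\gamma$ to the set.

If $\mathrm{cf}\,\alpha\ge\kappa$, the support of $r$ is bounded. Otherwise fix a cofinal sequence $\langle\alpha_\xi\rangle$ of length less than $\kappa$. Using closure, build a descending sequence of flat $r_\xi\in R_{\alpha_\xi}$ below $r\restriction\alpha_\xi$, and take a lower bound.

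Two flat conditions which agree at $0$ and on their common support are compatible. So the $\Delta$-system lemma gives the chain condition. $\square$

Let $\mathbb E$ consist of the triples $(\sigma,d,k)$ such that, for some $\gamma<\kappa$:

- $\sigma:\gamma+1\to2$;
- $d\subseteq\gamma+1$ is closed, contains $0$ and $\gamma$, and $\sigma$ vanishes on $d$;
- $k$ is a partial function of size less than $\kappa$ from $\kappa^+\times\kappa$ to the bounded subsets of $\kappa$.

The order is end-extension of $\sigma$ and $d$, and extension of $k$. The pairs $(\sigma,d)$ form an atomless $\kappa$-closed forcing of size $\kappa$. Hence $\mathbb E$ is equivalent to $\mathrm{Add}(\kappa,\kappa^+)$.

We restrict $\mathbb E$ to the dense set of conditions for which $\mathrm{dom}\,k=u\times(\gamma+1)$ for some $u$, and $k(\beta,0)\subseteq\gamma+1$ for all $\beta\in u$.

**Claim 2.** *There are projections $\pi_\alpha:\mathbb E\to R_\alpha$, each depending only on $R_\alpha$, such that $\pi_\alpha(p)\restriction\beta=\pi_\beta(p)$ for $1\le\beta<\alpha$.*

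**Proof:** Let $p=(\sigma,d,k)$, with $u$ and $\gamma$ as above. Coordinate $0$ of $\pi_\alpha(p)$ is $\sigma$. For $0<\beta\in u\cap\alpha$, coordinate $\beta$ names the closed set obtained as follows.

- Start with $k(\beta,0)$, if it is closed, is disjoint from $T_\beta$, and has its maximum in $d$. Otherwise start with $\{0\}$.
- Add all larger points of $d$.
- For consecutive points $\iota<\iota'$ of $d$, with $\iota$ at least the maximum of the starting set, add $k(\beta,\iota')$ if it is a closed subset of $(\iota,\iota']$ disjoint from $T_\beta$.

The remaining coordinates are trivial. This is a condition, since $\sigma$ forces $d\cap S=\emptyset$. The maps are order preserving and cohere.

Let $r\le\pi_\alpha(p)$. We may assume that $r$ is flat of height $\gamma'>\gamma$. Define $p'=(r(0),d\cup\{\gamma'\},k')$, where $k'\supseteq k$ has domain $(u\cup\mathrm{supp}\,r)\times(\gamma'+1)$. For nonzero $\beta\in\mathrm{supp}\,r$ put
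$$k'(\beta,\gamma')=r(\beta)\setminus(\gamma+1)\ \text{ if }\beta\in u,\qquad k'(\beta,0)=r(\beta)\ \text{ if }\beta\notin u.$$
All other new values are empty.

Since $r\restriction\beta$ forces $r(\beta)\cap\dot T_\beta=\emptyset$, it forces that these sets are used in the recipe above. By induction on $\beta$, $\pi_\alpha(p')$ is equivalent to $r$. $\square$

Let $B=\mathcal P(\kappa)/I$, and fix a $B$-name for an $\mathbb E$-generic. Once $R_\alpha$ is defined, Claim 2 gives a $B$-name $\dot H_\alpha$ for an $R_\alpha$-generic. These generics cohere.

For a generic $U\subseteq B$, let $j:V\to N$ be the generic ultrapower. By saturatedness, $N$ is well-founded and closed under $\kappa$-sequences in $V[U]$, and $j(\kappa)\ge\kappa^+$.

Using $2^\kappa=\kappa^+$ and the chain condition, arrange the usual bookkeeping. It gives $R_\alpha$-names $\dot X_\alpha$ for subsets of $\kappa$, such that each nice $R_{\kappa^+}$-name built from flat conditions occurs cofinally often.

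Together with $\dot T_\alpha$ we define $B$-names for flat conditions $m_\alpha,n_\alpha\in j(R_\alpha)$. It will be forced that:

(a) $m_\alpha\le j(r)$ for all $r\in H_\alpha$, and $m_\alpha(0)(\kappa)=1$;

(b) $m_\alpha\le n_\beta$ for all $\beta<\alpha$;

(c) $n_\alpha\le m_\alpha$, and $n_\alpha$ decides the statement $\kappa\in j(\dot X_\alpha)$.

Let $m_1$ be the characteristic function of $S$ on $\kappa$, followed by the two values $1,0$. At a limit $\alpha<\kappa^+$, the sequence $\langle n_\beta\mid\beta<\alpha\rangle$ is in $N$. Let $m_\alpha$ be a flat lower bound of it. Then (a) holds because the support of $j(r)$ is $j''\mathrm{supp}\,r$.

Given $m_\alpha$, choose $n_\alpha$ as in (c). Let $b_\alpha\in B$ be the Boolean value of "$n_\alpha\Vdash\kappa\in j(\dot X_\alpha)$". Say that $r\in R_\alpha$ *rejects* $\alpha$ if
$$b_\alpha\wedge\|r\in\dot H_\alpha\|=0.$$
Let $\dot T_\alpha$ name $X_\alpha\cap S$ if some condition in the $R_\alpha$-generic rejects $\alpha$, and $\emptyset$ otherwise. This defines $R_{\alpha+1}$, and hence $H_{\alpha+1}$ and $C_\alpha$.

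Let $\gamma$ be the height of $n_\alpha$, and set
$$m_{\alpha+1}=n_\alpha{}^\frown\big(C_\alpha\cup\{\kappa,\gamma\}\big).$$
We check that this is a condition. By (a), any generic containing $n_\alpha$ extends $j$ to $V[H_\alpha]$. Then $j(T_\alpha)\cap\kappa=T_\alpha$ is disjoint from $C_\alpha$, and $\gamma\notin j(S)$. If $T_\alpha\ne\emptyset$, some member of $H_\alpha$ rejects $\alpha$. In that case $b_\alpha\notin U$, so $\kappa\notin j(X_\alpha)$. Hence $\kappa\notin j(T_\alpha)$ in all cases. Clearly (a) and (b) hold for $m_{\alpha+1}$. This completes the recursion.

Let $H=H_{\kappa^+}$. In $V[U]$ set
$$U^*=\{\dot X_\alpha^H\mid b_\alpha\in U\}.$$
A generic containing $m_\alpha$ extends $j$ to $V[H_\alpha]$. For $\beta<\alpha$, this extension satisfies $\kappa\in j(X_\beta)$ iff $b_\beta\in U$.

Every $\kappa$-sequence of subsets of $\kappa$ in $V[H]$ belongs to some $V[H_\alpha]$, with all its members listed before $\alpha$. As in Section 4, it follows that $X_\alpha\in U^*$ iff $b_\alpha\in U$, and that $U^*$ is a $V[H]$-normal ultrafilter. It extends $U$ and contains $S$.

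Now $V[U]$ is a generic extension of $V[H]$, by the quotient of $B$ modulo the filter generated by $\{\|r\in\dot H\|\mid r\in H\}$. This quotient has the $\kappa^+$-c.c. In $V[H]$, let $J$ be the ideal of sets which the quotient forces to be outside $U^*$. Then $J$ is proper, normal and saturated. It includes $I$ and contains $\kappa\setminus S$. So $S$ is stationary and $NS_\kappa\restriction S\subseteq J$.

Conversely, let $X=\dot X^H\in J$, with $\dot X$ a nice name. Then for some $r\in H$,
$$\|\dot X^{\dot H}\in\dot U^*\|\wedge\|r\in\dot H\|=0.$$
Pick $\alpha$ with $r\in R_\alpha$ and $\dot X_\alpha=\dot X$. The first Boolean value is $b_\alpha$, so $r$ rejects $\alpha$. Hence $C_\alpha$ is disjoint from $X\cap S$. Thus $J=NS_\kappa\restriction S$. $\square$

**Proof of the Main Theorem:** Apply Theorem 5.1 in the model of Theorem 4.1. No short sequences are added, so (1) remains true. The ideal $NS_\kappa\restriction S$ contains $I$, so almost all members of $S$ have cofinality $\omega$. Remove the others. $\square$

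Both corollaries below are relative to the assumption of the Main Theorem.

**Corollary 5.2.** *It is consistent that a $\kappa^+$-c.c. forcing changes the cofinality of the first inaccessible $\kappa$ to $\omega$ and adds no bounded subsets of $\kappa$. Such a forcing preserves all cardinals.*

**Proof:** Force with the stationary subsets of $S$. The generic ultrapower is closed under $\kappa$-sequences and satisfies $\mathrm{cf}\,\kappa=\omega$. It has the same $V_\kappa$ as the ground model, since $\kappa$ is inaccessible and is the critical point. $\square$

**Corollary 5.3.** *It is consistent that $\kappa=2^{\aleph_0}$ is the first weakly inaccessible and $NS_\kappa\restriction S$ is saturated for a stationary $S$.*

**Proof:** By [B-T], a saturated ideal over $\kappa$ generates a saturated ideal after a $\kappa$-c.c. forcing $Q$, provided that forcing with the ideal makes $j(Q)$ $\kappa^+$-c.c. Let $Q$ add $\kappa$ Cohen reals. Then $j(Q)$ is c.c.c. Every new club contains an old one, so the generated ideal is again $NS_\kappa\restriction S$. $\square$

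## 6. Open problems

1. What is the exact strength of a saturated ideal over the first inaccessible? We have given only an upper bound.

2. Can such an ideal concentrate on an uncountable cofinality?

3. Can $NS_{\mu^+}$ restricted to cofinality $\mu$ be saturated, for a regular $\mu\ge\aleph_1$? This is Problem A.3 of [Gi], and the present method does not settle it.
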